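\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}\def\X{{\mathcal X}}\def\Y{{\mathcal Y}}
\def\Oc{{\mathcal O}}\def\sm{\smallsetminus}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Codimension of the Andreotti--Mayer Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the codimension of the Andreotti--Mayer locus $N_{g,k}$ in $\A_g$ for all $g$ and all $1\leq k\leq g-2$. It equals $g-1$, with the single exception of $N_{5,1}$. If $k\geq 2$ or $g\geq 11$, the products with an elliptic curve form the only component of this codimension. The proof is an induction on configurations of translates of a theta divisor which are tangentially degenerate along a curve.
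\end{abstract}

\maketitle

\section{Introduction}

The theta divisor of a general complex principally polarized abelian variety is smooth, while that of a Jacobian of genus $g\geq4$ is singular in dimension at least $g-4$. This led Andreotti and Mayer \cite{AM} to study the Schottky problem through the loci
$$N_{g,k}=\{(X,\Theta)\in\A_g:\dim\Sing\Theta\geq k\}.$$
The locus $N_{g,0}$ is a divisor \cite{Be}, and $N_{g,g-2}$ is the locus of products \cite{EL}. Mumford \cite{Mu} showed that $N_{g,1}$ has codimension at least $2$. Ciliberto and van der Geer \cite{CG} proved $\codim N_{g,k}\geq k+2$ for $1\leq k\leq g-3$. Their main theorem says that for $k=1$ equality occurs only in genus $4$ and $5$, so that $\codim N_{g,1}\geq4$ for $g\geq 6$. They conjectured the bound $\binom{k+2}{2}$ for components with generic endomorphism ring $\ZZ$. Grushevsky and Hulek \cite{GH} obtained the bound $5$ for components of $N_{g,2}$ with simple general member.

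For fixed $k$ none of these bounds grows with $g$. In the other direction, each $N_{g,k}$ with $k\leq g-2$ contains the locus $\A_1\times\A_{g-1}$, of codimension $g-1$. We show that this is the true value.

\begin{theorem}\label{main}
Let $g\geq3$ and $1\leq k\leq g-2$. Then
$$\codim_{\A_g}N_{g,k}=g-1,$$
except that $N_{5,1}$ has codimension $3$. If $k\geq2$ or $g\geq11$, then $\A_1\times\A_{g-1}$ is the only irreducible component of $N_{g,k}$ of codimension $g-1$.
\end{theorem}

We do not settle whether $N_{g,1}$ has further components of codimension exactly $g-1$ when $6\leq g\leq10$. Families of non-simple abelian varieties have codimension at least $g-1$, so the essential statement is the following.

\begin{theorem}\label{simple}
Let $k\geq1$ and let $N$ be an irreducible component of $N_{g,k}$ whose very general member is simple. Then $\codim N\geq g+k-2$ if $g+k\geq7$, and $\codim N\geq g+k-1$ if $g+k\geq12$.
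\end{theorem}

We start from Mumford's rank one degenerations, and from the observation of \cite{CG} that at the boundary singularities turn into tangential degeneracies of translates of a theta divisor. We carry these translates along in the induction. A configuration of $t$ translates in dimension $h$, degenerate along a curve, specializes to one of $t+1$, $t$ or $t-1$ translates in dimension $h-1$. The limit curve has to run around the whole degenerate fibre, and this imposes new conditions whenever translates are lost.

For this to work the limit must again be simple, and its translation points must remain independent. We obtain such limits from a formula of Ekedahl and van der Geer \cite{EG} and the Ax--Schanuel theorem \cite{Ga}. The use of Ax--Schanuel to force a subvariety of $\A_g$ to degenerate appears in \cite{GMST}.

\section{Tangentially degenerate configurations}

All fields are algebraically closed subfields of $\CC$ of finite transcendence degree. The \emph{$F$-locus} of a complex point $w$ of an $F$-variety is the smallest $F$-subvariety containing it. We denote its codimension by $\codim_Fw$, and call $w$ \emph{generic over $F$} if this is zero.

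Let $(B,\Xi)$ be a principally polarized abelian variety of dimension $h\geq2$, with $\Xi$ symmetric, and let $V=T_0B$. The translate $\Xi_p$ has the equation $\xi_p(z)=\xi(z-p)=0$. We put $d=\dim\Sing\Xi$, where $\dim\emptyset=-1$. If $B$ is defined over $F$, the tangent space at $w\in B$ to the $F$-locus of $w$ consists of the vectors $\partial w\in V$, with $\partial$ a derivation of $\CC$ over $F$. We write $K_F(w)\subseteq V^*$ for its annihilator. For simple $B$ we use the following facts; see \cite[Ch.~8]{De2} and, for the last one, \cite{EL}.
\begin{itemize}
\item[(S1)] No curve in $B$ is everywhere tangent to a fixed hyperplane of $V$.
\item[(S2)] Pulling back ${\rm Pic}^0B$ to the normalization of a curve has finite kernel.
\item[(S3)] $\dim(Y+Z)=\min(h,\dim Y+\dim Z)$ for subvarieties $Y,Z\subseteq B$.
\item[(S4)] $d\leq h-3$.
\end{itemize}

\begin{definition}
A \emph{configuration} $(B,P)$ consists of a simple $(B,\Xi)$ and a set $P\subset B$ of $t\geq1$ points, taken up to translation, whose differences generate a free group $M$ of rank $t-1$. We put
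$$D(P)=\Big\{z\in\bigcap_{p\in P}\Xi_p:\ \text{the }d\xi_p(z),\ p\in P,\text{ are linearly dependent}\Big\}$$
and $\delta(P)=\dim D(P)$. A \emph{circuit} of an irreducible $Y\subseteq D(P)$ is a minimal subset $R\subseteq P$ with $Y\subseteq D(R)$.
\end{definition}

For $t=1$ the set $D(P)$ is a translate of $\Sing\Xi$. For a sublattice $L\subseteq M$ let $F(L)$ be the field of definition of $B$ and the points of $L$, and put
$$\rho(L)=h\rk L-\trdeg\big(F(L)/F(0)\big).$$
For a subset $J\subseteq P$ we define $F(J)$ and $\rho(J)$ by means of the lattice of its differences. When working over $F(J)$ we place the origin in $J$. Finally we set
$$c_0(B)=\codim_{\overline\QQ}\,[B]\ \text{ in }\A_h,\qquad c(B,P)=c_0(B)+\rho(P).$$
Thus $c(B,P)$ is the codimension of the $\overline\QQ$-locus of $(B,P)$ in the fibre power $\X_h^{t-1}$ of the universal family. The number $\rho(J\cup p)-\rho(J)=\codim_{F(J)}p$ is non-decreasing in $J$. Hence, with $\rho(\emptyset)=0$,
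\begin{equation}\label{super}
\rho(J\cup J')+\rho(J\cap J')\geq\rho(J)+\rho(J').
\end{equation}

The next lemma refines the estimate for loci of tangential degeneracy in \cite[\S11]{CG}.

\begin{lemma}\label{move}
Let $Y\subseteq D(P)$ be irreducible of dimension $k\geq0$. Let $u:P\to\ZZ$ be non-constant, view it as a linear form on $M$, and suppose that $\rho(P)-\rho(\ker u)\leq k$. Then:
\begin{itemize}
\item[(i)] every circuit of $Y$ lies in a level set of $u$;
\item[(ii)] if a level set $J$ contains all circuits, then $\delta(J)\geq k+t-|J|$;
\item[(iii)] if two level sets $J,J'$ contain circuits, then $\delta(J)+\delta(J')\geq h$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $F=F(\ker u)$. We may take $u$ primitive on $M$ and zero on a given level set $J$. We can then write $p=p^0+u(p)w$ for all $p\in P$, with $p^0$ defined over $F$ and $\codim_Fw\leq k$. Let $z$ be a generic point of $Y$ over a field of definition of all the data.

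The space $K=K_F(w)$ contains no non-zero covector conormal to $Y$ at $z$. Otherwise the pairs $(z,[\lambda])$ with $\lambda\in K$ conormal at a smooth point $z$ would form a variety of dimension at least $k$. By (S1) it has finite fibres over $\PP(K)$, which has dimension at most $k-1$.

The covectors $\omega_p=d\xi_p(z)$ are conormal to $Y$. Differentiating $\xi_p(z)=0$ over $F$ gives
$$\omega_p(\partial z)=u(p)\,\omega_p(\partial w).$$
So if $\sum x_p\omega_p$ kills all $\partial z$, then $\sum u(p)x_p\omega_p$ lies in $K$ and therefore vanishes. Applied to the unique relation on a circuit, this gives (i).

In (ii) the $\omega_p$ with $p\notin J$ are independent, so no non-trivial combination of them kills all $\partial z$. The $\partial z$ form a space of dimension at most $\delta(J)$ containing $T_zY$, whence $t-|J|\leq\delta(J)-k$.

In (iii) a non-zero multiple of $w$ lies in the difference of two $F$-varieties of dimensions $\delta(J)$ and $\delta(J')$. The fibre of the difference map over it has dimension at least $k$. So $\delta(J)+\delta(J')\geq(h-k)+k$.
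\end{proof}

\begin{corollary}\label{drop}
Let $t\geq2$, $\delta(P)\geq k\geq0$ and $p\in P$. If $\rho(P)-\rho(P\sm p)\leq k$, then $\delta(P\sm p)\geq k+1$ or $d\geq t+k-1$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{move} to the indicator function of $p$. If $\{p\}$ is the only circuit, then $d\geq t+k-1$. Otherwise $Y\subseteq D(P\sm p)$. If moreover $\delta(P\sm p)=k$, then $Y$ is defined over $F(P\sm p)$. The locus $Z$ of $p$ over this field then satisfies $Y-Z\subseteq\Xi$, contrary to (S3).
\end{proof}

The idea of looking at the poles of the coefficients of a relation, used in the next proof, is taken from \cite[\S12]{CG}. Compare \cite{GH} and the corrigendum to \cite{CG}.

\begin{lemma}\label{pole}
If $t\geq2$ and $\delta(P)\geq k\geq1$, then $\delta(P\sm p)\geq k-1$ for some $p\in P$. Consequently every configuration satisfies $\delta(P)\leq d+t-1$.
\end{lemma}

\begin{proof}
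Take $Y\subseteq D(P)$ irreducible of dimension $k$. We may assume that $P$ is a circuit of $Y$. Suppose $\delta(P\sm p)\leq k-2$. Then a general complete intersection curve $\Gamma\subseteq Y$ avoids $D(P\sm p)$. On $\Gamma$ we can write $d\xi_p=\sum_{q\neq p}x_q\,d\xi_q$, where $x_q$ is a non-zero regular section of $\Oc_\Gamma(\Xi_p-\Xi_q)$. This bundle has degree zero, so $p-q$ is torsion by (S2), a contradiction. The last assertion follows by induction on $t$.
\end{proof}

\begin{lemma}\label{descent}
Let $\delta(P)\geq k\geq0$ and put $a=t+k-1-d$.
\begin{itemize}
\item[(i)] If $a>0$, there are $P'\subset P$ and $k'\geq k-1$ with
$$\rho(P)-\rho(P')\geq k+1,\qquad\delta(P')\geq k',\qquad|P'|+k'=t+k-2.$$
\item[(ii)] One has $\rho(P)\geq\min(2k+1,a)$. If $k\geq2$ and $a>0$, then $\rho(P)\geq\min(2k+1,a+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $t$. If $a>0$, then $t\geq2$, and we choose $p$ with $\delta(P\sm p)\geq k-1$. If $\delta(P\sm p)\geq k+1$, apply (i) to $P\sm p$ and $k+1$. Otherwise $P'=P\sm p$ will do, by Corollary \ref{drop}. Part (ii) is now clear if $a\leq0$ or $k=0$. In the other cases (i) and induction give $\rho(P)\geq k+1+\min(2k-1,a-2)$.
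\end{proof}

We need three known results. A simple $B$ has $c_0\geq1$ if $d\geq0$, and $c_0\geq3$ if $d\geq1$ \cite{AM,CG}. A simple fivefold with $d=2$ is a hyperelliptic Jacobian, so that $c_0\geq6$ \cite{Be}. Finally, if $\Xi$ is irreducible and is the sum of a curve $Y$ and a subvariety of codimension $2$, then $B$ is the Jacobian of $Y$ and $Y$ is an Abel--Jacobi curve \cite{Sc}.

\begin{corollary}\label{small}
Let $\delta(P)\geq1$. Then:
\begin{itemize}
\item[(i)] $c(B,P)\geq3$;
\item[(ii)] if $\delta(P)\geq2$ and $h\leq5$, then $c(B,P)\geq6$;
\item[(iii)] if $t=h\geq4$, then $\rho(P)\geq4$.
\end{itemize}
\end{corollary}

\begin{proof}
In (i) we may assume $d\leq0$. Then $t\geq2$ and $\rho(P)\geq\min(3,t-d)$, which suffices. In (ii) we may assume $d\leq1$, and we combine Lemma \ref{descent}(i) with (i).

For (iii), if some $\delta(P\sm p)\geq2$, then Lemma \ref{descent}(ii) gives $\rho(P)\geq\min(5,h-d+1)\geq4$. Otherwise a curve $Y\subseteq D(P)$ is a component of the intersection of any $h-1$ of the translates. Choose $p$ with $\delta(P\sm p)\geq0$. Then $\rho(P\sm p)\geq1$, and we are done unless the $F(P\sm p)$-locus $Z$ of $p$ has dimension at least $h-2$. In that case $Y-Z=\Xi$, so $Y$ is an Abel--Jacobi curve. After a translation, $Y$ is defined over $F(0)$. All of $P$ lies in $\{x:Y\subset\Xi_x\}$, which has dimension $h-2$. Therefore $\rho(P)\geq h(h-1)-h(h-2)=h$.
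\end{proof}

\section{Configurations and the boundary}

Let $P=\{0,b_1,\dots,b_s\}$ with $s=t-1$, and let $Z\subseteq\X_h^s$ be the $\overline\QQ$-locus of $(B,P)$. We abbreviate $c=c(B,P)$ and $c_0=c_0(B)$. Write period matrices and points as
$$\tau=\begin{pmatrix}\tau_1&\omega^t\\ \omega&\tau'\end{pmatrix},\qquad b_i=(\zeta_i,z_i)\in\CC\times\CC^{h-1},$$
and put $q=e^{2\pi i\tau_1}$ and $u_i=e^{2\pi i\zeta_i}$. The functions
$$q_1=u_1,\quad q_2=u_2/u_1,\quad\dots,\quad q_t=q/u_s$$
(with $q_1=q$ if $t=1$) define a smooth toroidal partial compactification of $\X_h^s$ over the rank one cusp; see \cite[Ch.~VI]{FC}. Its closed stratum $q_1=\dots=q_t=0$ is parametrized by the points $(B';z_1,\dots,z_s,\beta)$ of $\X_{h-1}^t$. Here $B'$ has period matrix $\tau'$ and $\beta$ is the class of $\omega$.

\begin{definition}
A \emph{limit} of $(B,P)$ is a point of the closure of $Z$ in this stratum, for some ordering of $P$, such that $(B',A)$ with $A=\{0,z_1,\dots,z_s,\beta\}$ is a configuration of $t+1$ points and $c(B',A)\leq c$.
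\end{definition}

\begin{proposition}\label{exist}
Assume $h\geq4$, $c_0\leq\binom{h-2}{2}$ and $c_0<h^2/4$. Then $(B,P)$ has a limit in each of the following cases:
\begin{itemize}
\item[(a)] $c\leq\binom{h-1}{2}$;
\item[(b)] there is a saturated $L\subseteq M$ of rank at most $1$ such that $c_0+\rho(L)\leq\binom{h-1}{2}$ and $\rho(L')-\rho(L)\leq(h-2)\rk(L'/L)$ for all $L'\supseteq L$.
\end{itemize}
\end{proposition}

We keep the assumptions on $h$ and $c_0$ in this section. The proof needs three lemmas.

\begin{lemma}\label{hodge}
The Hodge group $G$ of $B$ is ${\rm Sp}_{2h}$.
\end{lemma}

\begin{proof}
Suppose not. It suffices to show that the symmetric domain of $G$ has dimension at most $h(h+2)/4$, that is, codimension at least $h^2/4$. Since $B$ is simple, the irreducible summands of $H^1(B,\CC)$ have a common dimension $m$. A symplectic summand contributes at most $m(m+2)/8$ to the dimension of the domain, and a pair of dual summands at most $m^2/4$. This gives the bound if $m\leq h$.

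If $H^1(B,\CC)$ is irreducible, only one simple factor of $G_\RR$ is non-compact. If there are other factors, the same count applies to the non-compact one. If $G_\CC$ is simple, Satake's list \cite{Sa} leaves exterior powers for groups ${\rm SU}(m,1)$ and spin representations. Their domains have dimension at most $h+2$.
\end{proof}

Let $\lambda_i$ be the Chern classes of the Hodge bundle on a smooth toroidal compactification of $\A_h$. For an algebraic cycle $\eta$ of dimension $2h-1$ on $\A_h$, with closure $\overline\eta$, put
$$\langle\eta\rangle_h=\deg(\lambda_h\lambda_{h-1}\cdot\overline\eta).$$
The top $m$ classes $\lambda_i$ vanish where the torus rank is at least $m$ \cite{CMOP}. So $\langle\eta\rangle_h$ depends only on the class of $\eta$ in $H^*(\A_h,\QQ)$. It is zero if $\eta$ consists of non-simple abelian varieties. Indeed, the Hodge bundle then splits on an alteration, and the top Chern class of each summand has square zero by Mumford's relation.

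By \cite{EG}, on the space of degenerations of torus rank at most one, $\lambda_h$ is a non-zero multiple of the class of the zero section $\beta=0$ of the boundary. In particular $\lambda_h=0$ on $\A_h$. The zero section is homotopic to the map $\iota:\A_{h-1}\to\A_h$, $B'\mapsto E\times B'$, for a fixed elliptic curve $E$. Since $\lambda_{h-1}$ vanishes in higher torus rank, we get
\begin{equation}\label{loc}
\langle\lambda_{h-2}\,\eta\rangle_h=\kappa\,\langle\iota^*\eta\rangle_{h-1},\qquad\kappa\neq0,
\end{equation}
for all cycles $\eta$ of dimension $3h-3$.

Let $\pi:\X_h^s\to\A_h$ be the projection. Let $\theta_{ij}$ be the symmetric theta classes and Poincar\'e classes on $\X_h^s$, trivialized along the zero section, and put $\theta=\sum\theta_{ii}$.

\begin{lemma}\label{positive}
Let $0\leq r\leq\rho(P)$ and suppose $e=\binom{h-2}{2}-c+r\geq0$. Then
$$\big\langle\lambda_{h-2}\lambda_1^e\,\pi_*(\theta^{hs-r}[Z])\big\rangle_h>0.$$
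\end{lemma}

\begin{proof}
By Mumford's relation the $\lambda_i$ are also Segre classes. So $\lambda_i$ is represented by a positive multiple of the average, over the unit vectors $v$ of the Hodge bundle, of the $i$-th power of the semipositive $(1,1)$-form $|d\tau\cdot v|^2$. Let $\Lambda$ be the resulting form for $\lambda_h\lambda_{h-1}\lambda_{h-2}\lambda_1^e$. The class $\theta$ is represented by the semipositive Betti form $\Omega$. Its kernel is tangent to the leaves on which the real period coordinates of the $b_i$ are constant.

We first show that $\Omega^{hs-r}\wedge\Lambda$ is not identically zero on $Z$. Fix $j$ of the entries of $\tau$. Inside a leaf their level sets are affine linear, of codimension $hs+j$ in the universal cover. Let $\Phi$ be a positive-dimensional component, through a generic point of $Z$, of the intersection of such a level set with the preimage of $Z$. The Ax--Schanuel theorem \cite[Thm.~1.1]{Ga} gives
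$$\dim\Phi^{\rm Zar}+\dim Z\geq\dim\Phi+\dim S,$$
where $S$ is the smallest bi-algebraic subvariety containing the image of $\Phi$. By Lemma \ref{hodge}, $S$ dominates $\A_h$. It is then a torsion translate of an abelian subscheme, and $S=\X_h^s$ because the $b_i$ are independent. So $\dim\Phi\leq\dim Z-hs-j$.

By the constant rank theorem, at a general point the conormal forms of the leaf and the $j$ differentials span a subspace of $T^*Z$ of dimension $\min(\dim Z,hs+j)$. Take the $j=3h-3$ entries in the first three rows of $\tau$. Their differentials are independent on $Z$, by the case $s=0$ applied to $\pi(Z)$. Note that $\dim Z=(hs-r)+j+e$. We can therefore add $hs-r$ conormal forms of the leaf and keep independence. As $hs-r\geq hs-\rho(P)$, they can be chosen to span the cotangent space of the fibre of $Z\to\A_h$. We complete to a basis of $T^*Z$ by $e$ entries of $d\tau$. This proves the non-vanishing.

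To pass to intersection numbers we use a scaling argument as in \cite{DGH}. Adding a level structure, choose $m$ with $\theta+m\lambda_1$ ample on $\X_h^s$, and let $\Omega_0$ be a corresponding Fubini--Study form. Let $[\nu]$ be multiplication by $\nu$. The form $[\nu]^*\Omega_0$ represents $\nu^2\theta+m\lambda_1$, and extends to a suitable smooth compactification of a resolution of $Z$. Chern forms of the Hodge metric compute Chern numbers there \cite[Thm.~5.20]{Ko}, and $\lambda_h$ kills all boundary terms. Hence the number in the statement is
$$\lim_{\nu\to\infty}\int_Z\big(\nu^{-2}[\nu]^*\Omega_0\big)^{hs-r}\wedge\Lambda.$$
The integrand is non-negative. Over a given compact subset of $\A_h$ we have $\Omega_0\geq\epsilon\Omega$ for some $\epsilon>0$, and so $\nu^{-2}[\nu]^*\Omega_0\geq\epsilon\Omega$ for all $\nu$. Thus the limit is positive.
\end{proof}

\begin{lemma}\label{vanish}
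For a non-trivial irreducible algebraic representation $U$ of ${\rm Sp}_{2h}$, the map $\iota^*:H^*(\A_h,U)\to H^*(\A_{h-1},U)$ is zero.
\end{lemma}

\begin{proof}
Put $\Gamma={\rm Sp}_{2h-2}(\ZZ)$, and let $N$ be the unipotent radical of the stabilizer of a line in $H_1(E,\QQ)$. The map factors through $H^*(\Gamma\ltimes N(\ZZ),U)$. By van Est's theorem \cite{vE}, the cohomology of $N(\ZZ)$ is computed $\Gamma$-equivariantly by the complex $\bigwedge^\bullet({\rm Lie}\,N)^*\otimes U$. Restriction to the trivial subgroup is the projection to degree zero. This is a complex of semisimple representations of ${\rm Sp}_{2h-2}$, so it is the direct sum of its cohomology and an acyclic complex. Hence the image of $\iota^*$ lies in $H^*(\Gamma,U^N)$. The same holds for the opposite radical $N^-$. Now $U^N\cap U^{N^-}=0$, and $U^N\oplus U^{N^-}$ is a direct summand of the $\Gamma$-module $U$. The assertion follows.
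\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
(a) Put $r=\min(\rho(P),h-2)$. The hypotheses say that $e\geq0$ in Lemma \ref{positive}. The maps $[\nu]$ split the Leray spectral sequence of $\pi$, compatibly with products and base change. The symplectic invariants in $R^{2r}\pi_*\QQ$ are spanned by the monomials $f_a$ of degree $r$ in the $\theta_{ij}$. Since $r\leq h-1$, these monomials are linearly independent on the fibres of both $\X_h^s$ and $\X_{h-1}^s$, by the fundamental theorems of invariant theory (see \cite{DELV}).

Write the invariant part of the component of $[Z]$ in $H^*(\A_h,R^{2r}\pi_*\QQ)$ as $\sum\eta_af_a$. The $\eta_a$ are algebraic, being push-forwards of $[Z]$ times dual polynomials in the $\theta_{ij}$. By Lemma \ref{positive} and \eqref{loc}, there is an $a$ with $\langle\lambda_1^e\,\iota^*\eta_a\rangle_{h-1}\neq0$. On $\X_{h-1}^s$ choose a polynomial $\mu$ in the $\theta_{ij}$, of degree $(h-1)s-r$, dual to this $f_a$. Let $i:\X_{h-1}^s\to\X_h^s$ be induced by $B'\subset E\times B'$. Lemma \ref{vanish} gives
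$$\pi_*(\mu\cdot i^*[Z])=\iota^*\eta_a.$$

Move the $s$ points in the factor $E$ and then let $q_1,\dots,q_t\to0$. This is a homotopy from $i$ to the inclusion $j$ of $\{\beta=0\}$ in the closed stratum. The intersection product of the closure of $Z$ with that stratum is a cycle of codimension $c$ on $\X_{h-1}^t$, supported on the closure of $Z$. One of its components $Z'$ therefore satisfies
$$\big\langle\lambda_1^e\,\pi_*(\mu\cdot j^*[Z'])\big\rangle_{h-1}\neq0.$$
It follows that $B'$ is simple at a generic point of $Z'$.

Suppose that a non-trivial relation $\sum m_iz_i+m\beta=0$ holds on $Z'$. If all $m_i$ vanish, then $Z'$ is disjoint from $\{\beta=0\}$ or contained in it. In both cases $j^*[Z']=0$, because the normal bundle has top Chern class $\pm\lambda_{h-1}=0$. Otherwise $j^*[Z']$ is supported on a subgroup scheme of relative dimension $(h-1)(s-1)$. This is less than the degree of $\mu$, so $\mu$ vanishes there. Both cases are impossible, and a generic point of $Z'$ is a limit.

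(b) Apply (a) to the configuration formed by $0$ and a basis of $L$. Choose a sequence of generic points of its locus converging to its limit. Fix a basis of a complement of $L$ in $M$, say of rank $\sigma$. Over a point of the sequence, whose abelian variety we again call $B$, the fibre of $Z$ is a subvariety $Z_B\subseteq B^\sigma$ of codimension $\rho'=\rho(P)-\rho(L)$.

Let $\alpha_1,\alpha_2$ be orthonormal holomorphic $1$-forms on $B$. We claim that their $2\sigma$ pull-backs are generically independent on $Z_B$. Let $\Phi$ be a component of the intersection of $Z_B$ with a leaf of these forms, through a very general point $x$. By Lemma \ref{hodge}, the abelian subvariety generated by $\Phi-x$ has the form $S={\rm Hom}(M/L',B)$ with $L'\supseteq L$. The leaves have codimension $2\rk(M/L')$ in $S$. So Ax's theorem \cite{Ax} and the hypothesis on $L'$ give
$$\dim\Phi\leq\dim_x\big(Z_B\cap(x+S)\big)-2\rk(M/L')\leq\dim Z_B-2\sigma.$$
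This proves the claim. Put $\varphi_l=\prod_{m=1}^\sigma{\rm pr}_m^*(i\alpha_l\wedge\overline\alpha_l)$ for $l=1,2$. We conclude that $\varphi_1\varphi_2\,\theta^{\dim Z_B-2\sigma}$ has positive integral over $Z_B$.

Write $H_1(B,\RR)=H'\oplus\langle v_1,v_2\rangle$, where $v_1=(1,0)$ and $v_2=(\tau_1,\omega)$, and $H'=H_1(B',\RR)$ is spanned by the other periods. Fixing the $v_1$- and $v_2$-coordinates in each factor defines a real subtorus ${\mathbb T}\cong B'^\sigma$ of $B^\sigma$. The class of $Z_B$ is invariant under ${\rm Sp}_{2h}(\RR)$ by Lemma \ref{hodge}. A symplectic transformation carries $\varphi_1$ to a multiple of the class of ${\mathbb T}$, and $\varphi_2$ to the analogous class $\varphi'$ formed with a holomorphic $1$-form on $B'$. Hence
\begin{equation}\label{torus}
\int_{\mathbb T}[Z_B]\cdot\mu\neq0,\qquad\text{where }\mu=\varphi'\,\theta^{\dim Z_B-2\sigma}.
\end{equation}

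Choose the $v_2$-coordinates so that, along a subsequence, those of all differences of points of $P$ not lying in $L$ have non-zero limits in $\RR/\ZZ$. For a suitable ordering of $P$, all $q_j$ then tend to zero uniformly on ${\mathbb T}$. Let $\Sigma\subseteq B'^\sigma$ be the fibre, over the chosen limit for $L$, of the closure of $Z$ in the closed stratum. The sets $Z_B\cap{\mathbb T}$ eventually lie in any neighbourhood of $\Sigma$. By \eqref{torus} the class $\mu$ is non-zero on $\Sigma$, hence on a resolution of one of its components \cite[8.2.7]{Del}. That component has codimension at most $\rho'$. It is not contained in a coset of the kernel of a non-zero integral linear form, because $\varphi'$ vanishes on such cosets. Its generic point is the required limit.
\end{proof}

\section{Limits of curves}

Fix a limit of $(B,P)$, and let $\Xi'$ be the theta divisor of $B'$. Define $p_j\in B'$ for all $j\in\ZZ$ by
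$$p_0=0,\qquad p_j=z_j\quad(1\leq j\leq s),\qquad p_{j+t}=p_j+\beta.$$
A set of $t+1$, $t$ or $t-1$ consecutive points $p_j$ is called a \emph{cell}, a \emph{window} or a \emph{wall}, respectively. All cells have the same lattice of differences as $A$. For a subset $J$ of a cell we put
$$\Delta(J)=\rho(A)-\rho(J).$$
For a window $W$ this is $\codim_{F(W)}\beta$. In general
\begin{equation}\label{budget}
c\geq c(B',J)+\Delta(J).
\end{equation}

\begin{proposition}\label{curve}
Suppose $\delta(P)\geq1$. There are windows $W_y$ and non-empty finite sets $T_y\subseteq D(W_y)$, for $y\in\ZZ$, and irreducible curves in $B'$, called \emph{branches at $y$}, with the following properties.
\begin{itemize}
\item[(i)] $W_{y+1}$ is $W_y$ or the next window. For some $N>0$, replacing $y$ by $y+N$ translates all data by $\beta$.
\item[(ii)] A branch at $y$ meets $T_y$ and $T_{y+1}$. It lies in $D(H)$, where $H$ is $W_y\cap W_{y+1}$ or $W_y\cup W_{y+1}$. We call $H$ its \emph{support}.
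\item[(iii)] Every point of $T_y$ lies in $T_{y+1}$ or on a branch at $y$.
\item[(iv)] Let $Y$ be a branch at $y$ whose support is a wall $I$, and write $W_{y+1}=I\cup\{p\}$. Then every point of $Y\cap\Xi'_p$ lies on $\Xi'_{p-\beta}$ or in $T_{y+1}$.
\end{itemize}
The same statements hold with the order of the indices reversed.
\end{proposition}

\begin{proof}
Take an algebraic curve in the closure of $Z$ through the limit and a generic point, with local parameter $\epsilon$ at the limit. After a base change there is a family of curves $Y_\epsilon\subseteq D(P_\epsilon)$. Put $N={\rm ord}\,q$. The abelian varieties have a regular model whose special fibre is a cycle of $N$ $\PP^1$-bundles over $B'$, compactifying the line bundle of degree zero attached to $\beta$. Unroll this cycle to an infinite chain $(G_y)_{y\in\ZZ}$, where $G_y$ has fibre coordinate $v=u/\epsilon^y$. The chain maps to $B'$.

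Let $\Y_0$ be the flat limit of the curves. We may assume that none of its components lies in a double locus $G_{y-1}\cap G_y$. Indeed, on the normalized total space of the curves, such components have finitely many non-integral ratios ${\rm ord}\,u/{\rm ord}\,\epsilon$. A base change clearing the denominators moves them off the double loci. No new ones appear, since each new double locus maps isomorphically to an old one.

Let $T_y\subset B'$ be the image of $\Y_0\cap G_{y-1}\cap G_y$. The branches at $y$ are the images of those components of $\Y_0$ in $G_y$ which are not fibres. By (S2), every component meets both boundary sections of $G_y$, because $\beta$ is not torsion. Since $G_y$ is a Cartier divisor, every point of $\Y_0\cap G_y$ lies on a component contained in $G_y$. This gives (iii) and the first part of (ii).

Up to a common translation, the equations of the $t$ translates are
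$$\sum_{m\in\ZZ}q^{m(m-1)/2}(u/u_i)^m\,\xi(z-z_i+m\omega)=0,\qquad 0\leq i\leq s,$$
where $u_0=1$, $z_0=0$ and $\xi$ is the theta function of $\tau'$. Put $y_{i+lt}={\rm ord}(u_iq^l)$. This sequence is strictly increasing, because all $q_j$ tend to zero. For $y_j<y\leq y_{j+1}$ let $W_y$ be the window ending at $p_j$.

After division by suitable monomials, the equations restrict on $G_{y-1}\cap G_y$ to $\xi_p=0$ for $p\in W_y$. They do the same on $G_y$ if $y$ is none of the $y_j$. On $G_{y_j}$ they restrict to
\begin{equation}\label{walleq}
\xi_p=0\quad(p\in W_{y_j}\cap W_{y_j+1}),\qquad\xi_{p_j}+v\,\xi_{p_j-\beta}=0,
\end{equation}
up to a rescaling of $v$. The differentials of the limit equations are dependent along $\Y_0$. Suppose the first $t-1$ differentials in \eqref{walleq} are generically independent on a component. Then the last equation occurs in the relation, and its $v$-derivative gives $\xi_{p_j-\beta}=\xi_{p_j}=0$. So the component maps into $D(W_{y_j}\cup W_{y_j+1})$. This proves (ii), and (iv) is read off from the last equation in \eqref{walleq}.
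\end{proof}

By (ii) and (iii), any point of a set $T_y$ starts a \emph{path} $z_y,z_{y+1},\dots$, with $z_{y'}\in T_{y'}$, in which each step is constant or runs along a branch. Every path meets infinitely many branches, since $T_y$ is finite and $\beta$ is not torsion.

\section{A lower bound for configurations}

Define
$$f(n)=\begin{cases}3&n\leq6,\\ n-2&7\leq n\leq11,\\ n-1&n\geq12.\end{cases}$$
We call $(B,P)$ \emph{exceptional} if $B$ is the Jacobian of a generic curve $C$ of genus $4$ and $P$ consists of four independent generic points of the surface $\{x:C\subset\Xi_x\}$, which is a translate of $-W_2(C)$. In this case $d=0$, $\rho(P)=4$ and $c(B,P)=5$, and $\delta(P)=1$ by Corollary \ref{small}(ii). The difference of two points of $P$ is generic in $B$. No point of $P$ is generic over the other three, by Corollaries \ref{drop} and \ref{small}(ii).

\begin{theorem}\label{config}
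Let $(B,P)$ be a configuration with $\delta(P)\geq k\geq1$, and put $n=h+t+k-1$. Then $c(B,P)\geq f(n)$, unless $(B,P)$ is exceptional.
\end{theorem}

The proof occupies this section and the next two. We use induction on $h$, and for fixed $h$ on $n$. For $h=2$ the set $D(P)$ is finite, and for $n\leq6$ we have Corollary \ref{small}(i).

Suppose first that $t+k\geq h+2$, and argue by a further induction on $t$. A circuit of a $k$-dimensional subvariety has at most $h-k+1$ elements, so $\delta(P\sm p)\geq k$ for some $p$. If $\delta(P\sm p)\geq k+1$, we pass to $P\sm p$ and $k+1$. Otherwise Corollary \ref{drop} and (S4) give $c(B,P)\geq c(B,P\sm p)+2$. The outcome is
\begin{equation}\label{over}
c(B,P)\geq f(n-1)+2\geq f(n),
\end{equation}
unless we arrive at an exceptional subset. In that case $h=4$, $n=9$ and $c(B,P)\geq7=f(9)$.

If $t+k\leq h+1$, we add $k-1$ generic points to $P$. This does not change $c$, and $D(P)$ still contains a curve. So from now on we assume
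\begin{equation}\label{assume}
\delta(P)\geq1,\qquad t\leq h,\qquad n=h+t\geq7,\qquad c=c(B,P)<f(n).
\end{equation}
We must show that $(B,P)$ is exceptional.

\begin{claim}
The configuration $(B,P)$ has a limit.
\end{claim}

\begin{proof}
We know that $\rho=\rho(P)\geq\min(3,t-d)$, and that $\rho\geq4$ if $t=h$. This bounds $c_0$ as follows.
\begin{itemize}
\item If $h\geq8$, then $c_0\leq c\leq2h-2$.
\item If $h=7$, then $c\leq t+5$ and $\rho\geq t-4$, so $c_0\leq9$.
\item If $h=6$, then either $c\leq t+3$ and $\rho\geq t-3$, or $t=6$ and $c\leq10$. So $c_0\leq6$.
\item If $h=5$, then $c\leq t+2$. This excludes $d=2$, which would give $c\geq6+(t-2)$. So $\rho\geq t-1$ and $c_0\leq3$.
\item If $h=4$, then $c\leq t+1$. This excludes $d=1$, which would give $c\geq3+(t-1)$. So $\rho\geq t$ and $c_0\leq1$.
\end{itemize}
Thus the hypotheses on $c_0$ in Proposition \ref{exist} hold. Case (a) applies unless $h=4$, or $h=t=5$ and $c=7$.

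In these remaining cases we show that $\rho(L)\leq\rho-2$ for every $L$ of rank less than $t-1$. If not, Lemma \ref{move} applies with $k=1$. It yields a proper subset $J$ with $\delta(J)\geq t+1-|J|$ or with $\delta(J)\geq h/2$. For $h=4$ this contradicts Corollary \ref{small}(ii). For $h=5$ we apply Lemma \ref{descent}(i) to $J$. The first alternative gives $c\geq3+f(8)$ by induction, and the second gives $c\geq4+6$. Both are false.

Now take $L$ of least rank among the saturated sublattices which maximize $\rho(L)-(h-2)\rk L$. By what we have just shown, $\rk L\leq1$ and $c_0+\rho(L)\leq c-2\leq\binom{h-1}{2}$. So case (b) applies.
\end{proof}

We fix a limit and the data of Proposition \ref{curve}. From now on $d$ denotes $\dim\Sing\Xi'$, so that $d\leq h-4$. If $J$ is a non-exceptional subset of a cell with $\delta(J)\geq1$, then \eqref{budget} and induction give
\begin{equation}\label{ind}
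f(n)>c\geq f\big(h+|J|+\delta(J)-2\big)+\Delta(J).
\end{equation}

\begin{claim}\label{nocell}
Every subset $J$ of a cell satisfies $|J|+\delta(J)\leq t+1$. In particular, the support of each branch is a window or a wall.
\end{claim}

\begin{proof}
By \eqref{ind} a counterexample is exceptional. Then $t=3$ and $J$ is a cell, say $\{p_0,\dots,p_3\}$. The differences $p_3-p_2$ and $p_4-p_3=p_1-p_0$ are independent generic points of $B'$. So the window $W=\{p_2,p_3,p_4\}$ has $\rho(W)=0$. Since $d=0$, Lemma \ref{descent}(ii) shows that $D(W)$ is empty. But it contains a set $T_y$.
\end{proof}

\begin{lemma}\label{cross}
For every window $W$ one of the following holds.
\begin{itemize}
\item[(i)] A circuit of some branch meets both $W$ and $W+\beta$, and $\Delta(W)\geq2$.
\item[(ii)] $\Delta(W)\geq\max(1,h-t)$.
\item[(iii)] There are $J_1,J_2\subseteq W$, with at most one common point, such that $\delta(J_i)\geq0$ and
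$$|J_1|+|J_2|\geq t,\qquad\delta(J_1)+\delta(J_2)\geq h-1-\Delta(W).$$
\end{itemize}
\end{lemma}

\begin{proof}
If a circuit meets both $W$ and $W+\beta$, then $\Delta(W)\geq2$ by Lemma \ref{move}(i). Assume that no circuit does. Follow a path from the window $W$ to the window $W+\beta$. The condition $z_y\in D(W_y\cap W)$ holds at the start and fails at the end. Choose $y$ such that it holds at $y$ and fails at $y+1$. Put
$$z=z_y,\qquad J_1=W_y\cap W,\qquad J_2+\beta=W_{y+1}\cap(W+\beta).$$
If $z\in D(J_2+\beta)$, then $\beta\in D(J_1)-D(J_2)$, which gives (iii). This happens in particular if the step runs along a branch, because a circuit of that branch cannot lie in $W$.

Otherwise $z=z_{y+1}$. Take a non-trivial relation among the $d\xi_p(z)$ with $p\in W_{y+1}$. It involves a point of $J_2+\beta$, and its part $\lambda$ supported on $J_2+\beta$ is non-zero. Differentiating over $F=F(W)$ as in Lemma \ref{move} shows that $\lambda\in K_F(\beta)$. So $\Delta(W)\geq1$, and by (S1) the point $\beta$ is algebraic over $F([\lambda])$. On the other hand, $z\in D(J_1)$ and $\lambda$ lies in the span of the dependent covectors $d\xi_p(z)$, $p\in J_1$. By Claim \ref{nocell},
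$$h-1-\Delta(W)\leq\trdeg_F[\lambda]\leq\delta(J_1)+|J_1|-2\leq t-1.$$
This is (ii).
\end{proof}

We call a wall \emph{occupied} if it is the support of a branch.

\section{The case $h=4$}

Here $B'$ is a simple threefold. So $d\leq0$, and $\delta(J)\leq1$ for all $J$. Lemma \ref{cross} gives $\Delta(W)\geq1$ for every window. By Corollary \ref{drop},
\begin{equation}\label{three}
\rho(J)-\rho(J\sm p)\geq2\qquad\text{whenever }\delta(J)=1\text{ and }p\in J.
\end{equation}

\begin{claim}
The case $t=3$, $c\leq4$ does not occur.
\end{claim}

\begin{proof}
Let $W=\{p_1,p_2,p_3\}$, say, contain the support of a branch. By \eqref{budget} and Corollary \ref{small}(i), $\Delta(W)=1$. By \eqref{three}, every support then lies in one of the sets $W+j\beta$.

Follow a path from that branch, and let $z$ be its position after the last branch with support in $W$. The path stays at $z$ through the windows $\{p_2,p_3,p_4\}$ and $\{p_3,p_4,p_5\}$. Moreover $z\in D(H)$ and $z'=z-\beta\in D(H')$ for some $H,H'\subseteq W$. Since $\beta$ has transcendence degree $2$ over $F(W)$, the points $z$ and $z'$ are independent generic points of curves $Y$ and $Y'$ defined over $F(W)$.

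In particular $Y\subseteq\Xi'_{p_2}\cap\Xi'_{p_3}$, so $d\xi_{p_2}(z)$ and $d\xi_{p_3}(z)$ kill $T_zY$. The covector $d\xi_{p_4}(z)=d\xi_{p_1}(z')$ is non-zero and depends only on $z'$. By (S1) it does not kill $T_zY$. Since $z\in D(\{p_2,p_3,p_4\})$, we get $Y\subseteq D(\{p_2,p_3\})$. In the same way $Y'\subseteq D(\{p_1,p_2\})$. Now \eqref{three} and \eqref{super} give $\rho(W)\geq4$, so $c\geq5$.
\end{proof}

\begin{claim}
If $t=4$ and $c\leq5$, then $(B,P)$ is exceptional.
\end{claim}

\begin{proof}
By \eqref{ind} every window has $\delta(W)=0$. So there is an occupied wall, say $I=\{p_1,p_2,p_3\}$. Every occupied wall has $\rho\geq3$ by Lemma \ref{descent}(ii). If a neighbouring wall were occupied, the window $W$ containing both would have $\rho(W)\geq5$ by \eqref{three}, and so $c\geq6$. If $\{p_3,p_4,p_5\}$ were occupied, \eqref{super} would give $c\geq6$. Hence only the walls $I+j\beta$ are occupied.

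Return to the proof of Proposition \ref{curve}. By Lemma \ref{hodge}, the curve $Y_\epsilon$ has $m$ times the minimal class, for some integer $m\geq1$. Let $\Gamma$ be the push-forward to $B'$ of one period of the cycle $\Y_0$. Its class is the image of $[Y_\epsilon]$ under the projection $H_1(B)\to H_1(B')$, so $\Gamma\cdot\Xi'=3m$.

The last equation in \eqref{walleq} determines $v$ at the generic point of each branch, because the sets $D(W)$ are finite. So $\Gamma$ is at most the one-dimensional cycle of the scheme $\Xi'_{p_1}\cap\Xi'_{p_2}\cap\Xi'_{p_3}$. The complete intersection $\Xi'_{p_1}\cap\Xi'_{p_2}$ has degree $6$ and no embedded points. Its Koszul complex shows that $\xi_{p_3}$ does not vanish on it. Thus $3m<6$, that is, $m=1$.

By Matsusaka's criterion \cite{Ma}, $B$ is a Jacobian and $D(P)$ contains an Abel--Jacobi curve. So $c_0\geq1$, and $\rho(P)\geq4$ by the count in the proof of Corollary \ref{small}(iii). Since $c\leq5$, both are equalities, and $(B,P)$ is exceptional.
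\end{proof}

\section{The case $h\geq5$}

We now derive a contradiction from \eqref{assume}. We shall use Mumford's description of the limit of the singular locus at a rank one boundary point $(B',\beta)$; see \cite{Mu}, \cite[\S15]{CG}. It is contained in the union of a copy of $\Sing\Xi'$ in the double locus and the set
\begin{equation}\label{vert}
\{(z,u):\ \xi(z)=\xi_\beta(z)=0,\ \ d\xi(z)+u\,d\xi_\beta(z)=0,\ \ u\neq0\}.
\end{equation}

\begin{claim}\label{base}
One has $c_0(B')\geq2d+1$, and $c_0(B')\geq2d+2$ if $d\geq4$.
\end{claim}

\begin{proof}
This is clear for $d\leq0$. For $d\geq1$, induction gives $c_0(B')\geq f(h-1+d)$, where $h-1\geq d+3$. This suffices unless $\dim B'=7$, $d=4$ and $c_0(B')=9$.

In that case Proposition \ref{exist}(a), with $t=1$, gives a limit $(B'',\gamma)$ of $B'$. By \eqref{vert} and (S4), either $\delta(\{0,\gamma\})\geq4$, or $\Sing\Xi''$ and its translate by $\gamma$ share a component of dimension $3$. In both cases $\dim\Sing\Xi''=3$ and $\rho(\{0,\gamma\})\geq5$. In the first case this follows from Lemma \ref{descent}(i), and in the second $\gamma$ is defined over the field of $B''$. So $9\geq5+f(9)$, which is false.
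\end{proof}

\begin{claim}\label{two}
Every window has $\Delta(W)\geq1$, and $\Delta(W)\geq2$ if $t\leq h-2$.
\end{claim}

\begin{proof}
It suffices to exclude case (iii) of Lemma \ref{cross} when $\Delta=\Delta(W)\leq1$. Put $k_i=\delta(J_i)$ and $a_i=|J_i|+k_i-1-d$. By \eqref{super} and Lemmas \ref{descent} and \ref{pole},
$$c\geq c_0(B')+\rho(J_1)+\rho(J_2)+\Delta,\qquad\rho(J_i)\geq\min(2k_i+1,a_i),\qquad a_i\geq2k_i-2d.$$
By Claim \ref{base}, $c_0(B')+\rho(J_i)\geq2k_i+1$ for both $i$. So if $\rho(J_i)\geq2k_i+1$ for one $i$, then
$$c\geq2(k_1+k_2)+2+\Delta\geq2h-\Delta\geq n-1,$$
a contradiction. Hence $a_i\leq\rho(J_i)\leq2k_i$ for both $i$, and
$$c\geq c_0(B')+a_1+a_2+\Delta\geq c_0(B')-2d+n-3\geq n-2.$$

It follows that $n\geq12$ and that equality holds throughout. Thus $\rho(J_i)=a_i$ and $c_0(B')=2d+1$, whence $d\leq3$. By Lemma \ref{descent}(ii), $k_i\geq2$ forces $a_i=0$. Say $k_1\geq k_2$. Then $k_1\geq2$, so $a_1=0$ and $k_1\leq d\leq h-4$. Therefore $k_2\geq2$, and $a_2=0$ as well. We get $n-2=2d+1+\Delta\leq8$, a contradiction.
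\end{proof}

\begin{claim}\label{finite}
Every window has $\delta(W)=0$.
\end{claim}

\begin{proof}
Suppose $\delta(W)\geq1$. If $W$ is not exceptional, then \eqref{ind} and Claim \ref{two} force $\Delta(W)=1$, $n\in\{7,12\}$ and $t\geq h-1$. So $h=t=6$. But then \eqref{over} gives $c(B',W)\geq f(10)+2$, and $c\geq11=f(12)$.

If $W$ is exceptional, then $n=9$, and again $\Delta(W)=1$. Every proper subset $J\subset W$ has $\delta(J)\leq0$. For $|J|\leq2$ this holds because $d=0$ and $\rho(J)=0$. For $|J|=3$ it holds because $c(B',J)<5=f(7)$. By Lemma \ref{move}(i), every circuit of a branch lies in some $W+j\beta$, and hence equals it. So a path from $W$ to $W+\beta$ is constant between these windows, and $\beta\in D(W)-D(W)$. This gives $\Delta(W)\geq2$, a contradiction.
\end{proof}

Thus $t\geq2$ and all supports are walls. An occupied wall $I$ has $\delta(I)=1$, because $\Xi'$ is ample. It has $\Delta(I)\leq2$ by \eqref{ind}, or by \eqref{budget} if it is exceptional.

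\begin{claim}\label{dsmall}
One has $d\leq t-2$.
\end{claim}

\begin{proof}
Suppose $d\geq t-1$, so that $t\leq h-3$. Applying \eqref{ind} to a single point gives $\rho(A)\leq2$. By Claim \ref{two}, every window has $\Delta(W)=2$ and $\rho(W)=0$. By Lemma \ref{move}(i), all circuits of branches are then single points. So cases (i) and (ii) of Lemma \ref{cross} are impossible. In case (iii), Lemma \ref{descent}(ii) gives $|J_i|+\delta(J_i)\leq d+1$, whence $n-3\leq2d+2$. By Claim \ref{base}, $c\geq c_0(B')+2\geq n-2$. If $n\geq12$, then $d\geq4$ and we even get $c\geq n-1$. This contradicts \eqref{assume}.
\end{proof}

In particular $t\geq3$, since an occupied wall exists.

\begin{claim}\label{cheap}
Let $I$ be occupied and $p\in I$. If $\rho(I)-\rho(I\sm p)\leq1$, then $\Delta(I\sm p)\leq1$.
\end{claim}

\begin{proof}
Corollary \ref{drop} and Claim \ref{dsmall} give $\delta(I\sm p)\geq2$. Lemma \ref{descent}(i) and induction then yield $c\geq\Delta(I\sm p)+3+f(n-4)$. Now use $f(n)-f(n-4)\leq5$.
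\end{proof}

Let $I$ be an occupied wall and $Y$ a branch with support $I$. Renumber so that $I=\{p_1,\dots,p_{t-1}\}$. Let $W=I\cup\{p_t\}$, and let $I^+=W\sm p_1$ be the next wall. The curve $Y$ is defined over $F(I)$, and the finite set $S=Y\cap\Xi'_{p_t}$ over $F(W)$. We record two facts.
\begin{itemize}
\item[(A)] The set $S$ contains at least $h-1-\Delta(I)+\Delta(W)$ points which are algebraically independent over $F(I)$. Indeed, this number is $\trdeg_{F(I)}p_t$, and by (S2) the divisor cut out by $\Xi'_{p_t}$ on $Y$ determines $p_t$ up to finitely many choices.
\item[(B)] If $I^+$ is not occupied, then every point of $S$ lies on $\Xi'_w$ with $w=p_t-\beta$ or $w=p_1+\beta$. This follows from parts (iv) and (iii) of Proposition \ref{curve}.
\end{itemize}

\begin{claim}\label{iso}
For every occupied wall $I$, the wall itself and both windows containing it have $\Delta=2$, and the two neighbouring walls are not occupied.
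\end{claim}

\begin{proof}
By symmetry it is enough to consider $W$ and $I^+$. Suppose $\Delta(W)=1$. By (A) the set $S$ has at least three points. If $I^+$ were not occupied, two of them would lie on the same $\Xi'_w$ in (B). Then $w$ would lie on two distinct translates of $\Xi'$ defined over $F(W)$, contrary to $\Delta(W)=1$. So $I^+$ is occupied. Moreover
$$\rho(I^+)-\rho(I\cap I^+)\leq\rho(W)-\rho(I)\leq1.$$
Claim \ref{cheap} gives $\Delta(I\cap I^+)\leq1$. Hence $I$, $I^+$ and the next window all have $\Delta=1$.

Repeating the argument, we find that all walls and windows have $\Delta=1$. So each $p_j$ is generic over the preceding $t-1$ points, and therefore $\rho(I)=0$. This contradicts Lemma \ref{descent}(ii) and Claim \ref{dsmall}.

Thus $\Delta(W)=\Delta(I)=2$. If $I^+$ were occupied, the displayed inequality and Claim \ref{cheap} would give $\Delta(I)\leq\Delta(I\cap I^+)\leq1$.
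\end{proof}

\begin{proof}[End of the proof of Theorem \ref{config}]
Suppose that only the walls $I+j\beta$ are occupied. A path leaving $Y$ then provides a point
$$z\in Y\cap\Xi'_{p_t}\cap(D(I)+j\beta),\qquad j\geq1.$$
The pair $(z,\beta)$ has transcendence degree at most $2$ over $F(I)$, and $p_t\in\Xi'_z$. So $\Delta(I)\geq(h-3)+1\geq3$, which is false.

Hence there is an occupied wall $I_1$ containing $p_t$. It is not a neighbour of any $I+j\beta$, so $t\geq4$. Since $\Delta(I_1)=2$, Claim \ref{cheap} shows that $p_t$ has codimension at least $2$ over the field of $I$ and $\beta$. As $\Delta(I)=2$, it follows that $\beta$ is generic over $F(I)$. By Claim \ref{iso}, the point $p_t-\beta$ is generic over $F(I)$ too. So both points $w$ in (B) are generic over $F(I)$.

Let $h\geq6$. By (A) and (B), three points $x_1,x_2,x_3\in S$, independent over $F(I)$, lie on the same $\Xi'_w$. The $F(W)$-locus of $w$ has codimension $2$, so it is a component of $\Xi'_{x_1}\cap\Xi'_{x_2}$. It is therefore defined over the field of $I$, $x_1$ and $x_2$, and over this field $x_3$ is a generic point of $Y$. Consequently $w\in\Xi'_x$ for all $x\in Y$. This is impossible for generic $w$.

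Let $h=5$, so that $n$ is $9$ or $10$. Then $f(n)=f(n-2)+2$, and by \eqref{ind} every occupied wall is exceptional. Thus $t=5$, and a translate $I_2$ of $I_1$ by a multiple of $\beta$ shares exactly two points with $I$. The union $I\cup I_2$ is a cell. By \eqref{super}, $c\geq4+4-0=f(10)$. This is the final contradiction.
\end{proof}

\section{The codimension of $N_{g,k}$}

\begin{proof}[Proof of Theorem \ref{simple}]
The component $N$ is defined over $\overline\QQ$, and a generic point $B$ of it is simple. Apply Theorem \ref{config} with $t=1$, so that $n=g+k$ and $c(B,P)=\codim N$.
\end{proof}

The principally polarized abelian varieties with an abelian subvariety of dimension $a$ form countably many families of codimension $a(g-a)$. For $a=1$ there is one irreducible family ${\mathcal E}_m$ for each degree $m\geq1$ of the elliptic curve \cite[\S9]{De1}. It is given by the period matrices with $\omega=(1/m,0,\dots,0)$, and ${\mathcal E}_1=\A_1\times\A_{g-1}$.

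\begin{lemma}\label{ell}
If $g\geq3$ and $m\geq2$, then ${\mathcal E}_m$ is not contained in $N_{g,1}$.
\end{lemma}

\begin{proof}
Suppose it is, and let $\tau_1\to i\infty$. For very general $\tau'$, the variety $B'$ is simple and $\Xi'$ is smooth. So \eqref{vert} contains a curve, lying over a complete curve $Y\subset B'$. Along $Y$ the coordinate $u$ is a nowhere vanishing section of a torsion line bundle, hence locally constant. Locally in $\tau'$ we thus get a family of curves on which $u=u(\tau')$.

Put $\psi=\xi+u\xi_\beta$ and $\lambda=d\xi_\beta$. Differentiate the equations $\xi=\xi_\beta=0$ with respect to $\tau'$ and use $d\psi=0$. By the heat equations, the Hessian of $\psi$ in $z$ vanishes along $Y$. Now differentiate $d\psi=0$. It follows that the third derivatives $\partial_i\partial_j\partial_l\psi$ are a constant multiple of $U_{ij}\lambda_l$, where
$$U_{ij}=(1+\delta_{ij})\,\partial u/\partial\tau'_{ij}.$$
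By symmetry, $U$ is a multiple of $\lambda\otimes\lambda$. But $U$ is constant along $Y$, while $[\lambda]$ is not, by (S1). So $U=0$ and $u$ is constant.

Then $\psi$ itself satisfies the heat equations, and we conclude by the argument of \cite{AM}. Suppose that the $z$-derivatives of $\psi$ of order at most $r\geq1$ vanish on the family of curves. Differentiating those of order $r-1$ with respect to $\tau'$ shows that those of order $r+1$ vanish too. Hence $\psi=0$ and $\Xi'=\Xi'_\beta$, which is absurd because $\beta\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The locus $N_{g,k}$ contains ${\mathcal E}_1$, of codimension $g-1$. By Lemma \ref{ell}, every other component with non-simple very general member has codimension at least $g$.

A component with simple very general member requires $g\geq k+3$, by (S4). If $k\geq2$, then $g+k\geq7$, and Theorem \ref{simple} gives codimension at least $g$. If $k=1$, it gives codimension at least $g-1$ for $g\geq6$, and at least $g$ for $g\geq11$. For $k=1$ and $g=4,5$ the codimension is at least $3$, and in genus $5$ this value is attained by the Jacobian locus.
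\end{proof}

\end{document}
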